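\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sca}[1]{\left\langle#1\right\rangle}
\newcommand{\nor}[1]{\left\Vert #1\right\Vert}
\newcommand{\tc}[1]{\left\Vert #1\right\Vert_{\mathrm{tc}}}
\newcommand{\ncl}[1]{\left[ #1 \right]^{-\|\cdot\|}}
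\newcommand{\qand}{\quad\text{and}\quad}

\begin{document}

\title[Uncomplemented ideals]{Uncomplemented ideals in \\ separable C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable C*-algebra that contains the compact operators as an uncomplemented subspace.
This answers in the negative the bounded linear lifting problem for separable C*-algebras, and the question of Oikhberg and Rosenthal on the mixed separable extension property.
A second example is the reduced C*-algebra of a linear group: it has a quotient map with local completely positive liftings but with no Lipschitz section.
Furthermore we prove that a $\sigma$-unital C*-algebra is complemented in all of its extensions with separable quotient if and only if its corona algebra is subhomogeneous.
\end{abstract}

\maketitle

\section{Introduction}

In 1941 Sobczyk \cite{Sob41} proved that $c_0$ is complemented in every separable Banach space that contains it.
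By an earlier extension theorem of Borsuk, every closed ideal of a separable commutative C*-algebra is complemented as well.
The search for non-commutative versions of these results was taken up in the 1970's by Andersen \cite{And74}, Ando \cite{Ando75}, and Choi and Effros \cite{CE76, CE77}.
Their work shows that an extension of C*-algebras
\begin{equation}\label{eq:ext}
0 \longrightarrow J \longrightarrow B \stackrel{q}{\longrightarrow} B/J \longrightarrow 0
\end{equation}
with separable quotient has a bounded linear section when $B/J$ has the bounded approximation property, and a completely positive one when $B/J$ is nuclear.
Anderson \cite{And78} discovered that completely positive sections need not exist, and further examples were found by Wassermann \cite{Was91} and by Haagerup and Thorbj{\o}rnsen \cite{HT05}.
What remained is the \emph{bounded linear lifting problem}: does (\ref{eq:ext}) have a bounded linear section whenever $B$ is separable?
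In other words, is every closed ideal of a separable C*-algebra complemented as a Banach space?

The case of the compact operators $\K$ has received particular attention.
Kirchberg showed that $\K$ need not be the range of a completely bounded projection on a separable superspace.
Oikhberg and Rosenthal \cite{OR01} gave another proof, and asked if a bounded projection always exists; in their terminology, if $\K$ has the mixed separable extension property.
See \cite{JO01, NR03, Oza01} for these questions and their relatives.
As far as we know both have remained open.
The examples just mentioned do not decide them, since their obstructions already occur on a finite dimensional operator system and involve matrices of unbounded size.
At the level of Banach spaces, every finite dimensional subspace of $B/J$ lifts contractively.

Our way of recovering matrix norms from a merely bounded map shares a feature with Morita theory.
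Eleftherakis and Kakariadis \cite{EK17} call two operator spaces $E$ and $E'$ strongly TRO equivalent when
\begin{equation}\label{eq:tro}
E' = \ncl{M_2 E M_1^*} \qand E = \ncl{M_2^* E' M_1}
\end{equation}
for ternary rings of operators $M_1$ and $M_2$.
The point is that the two sides are governed by unrelated coefficient algebras, and that a bimodule map on one space determines a bimodule map on the other \cite[Proposition 3.7]{EK17}.
We likewise keep the two sides separate in the equivalence between $E$ and $M_k(E)$, where the left and the right coefficients come from two different abelian subgroups of a finite Heisenberg group.
Averaging makes any bounded map a bimodule map over these subgroups.
Both subgroups have cyclic vectors in every irreducible representation, and then the passage through (\ref{eq:tro}) does not increase norms; this last fact is a theorem of Smith \cite{Smi91}.

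In the current paper we use this mechanism to answer both questions in the negative.
Section \ref{S: tc} introduces the trace coefficients of a group, which record how a bounded map acts on a unitary representation.
The key result is that they obey the same estimate on Heisenberg groups as the coefficients of unitary representations do (Theorem \ref{T: key}).

In Section \ref{S: unc} we chain infinitely many such estimates, with summable errors, inside a group $\Gamma$ of $5 \times 5$ matrices over $\bF_2[t]$.
The outcome is a criterion for an ideal to be uncomplemented (Theorem \ref{T: criterion}).
It produces a separable C*-algebra in which a $c_0$-sum of matrix algebras is uncomplemented (Theorem \ref{T: matrices}), and one in which $\K$ is uncomplemented (Corollary \ref{C: K}).

Section \ref{S: app} contains applications.
First we show that the stabilization of a non-zero operator space never has the mixed separable extension property (Corollary \ref{C: MSEP}).
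Next we prove that the exact C*-algebra $\ca_r(\Gamma)$ has an uncomplemented ideal (Theorem \ref{T: group}).
Thus even the existence of local completely positive liftings does not guarantee a bounded section.
Finally we determine the ideals for which the lifting problem has a positive answer: a $\sigma$-unital C*-algebra $J$ is complemented in every extension with separable quotient if and only if $\M(J)/J$ is subhomogeneous (Theorem \ref{T: corona}).

Several further ingredients are borrowed.
Comparing averaged traces through a summable series is the method of Enflo \cite{Enf73} and Szankowski \cite{Sza81} for the approximation property.
Heisenberg estimates in $\SL_3$ go back to Lafforgue \cite{Laf08}, and were applied to completely bounded multipliers by Lafforgue and de la Salle \cite{LS11}.
The scheme of Proposition \ref{P: chain}, which moves around the six root subgroups, is adapted from the work of Oppenheim \cite{Opp23} and of de Laat and de la Salle \cite{dLdlS23} on Banach property (T).
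Matrix groups of the shape of $\Gamma$ appear in the work of Thom \cite{Tho10}, and cocycles that tend to the trivial one were used by Ioana, Spaas and Wiersma \cite{ISW20} to obstruct completely positive liftings.

\section{Preliminaries}\label{S: pre}

Ideals are closed and two-sided, and a projection on a Banach space is a bounded idempotent.
We write $\K = \K(\ell^2)$ and $\tr$ for the normalized trace of a matrix algebra.
For a sequence of C*-algebras, $\prod_n A_n$ is the $\ell^\infty$-sum and $\bigoplus_n A_n$ is the $c_0$-sum.
General references are \cite{BO08, Ped79}.

\subsection{Extensions}

A \emph{section} of (\ref{eq:ext}) is a map $\sigma \colon B/J \to B$ with $q \circ \sigma = \id$.
A bounded linear section exists if and only if $J$ is the range of a projection on $B$.
The extension is \emph{locally split} if $B$ is unital and every finite dimensional operator system in $B/J$ has a unital completely positive lifting to $B$.

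We denote the multiplier algebra of $J$ by $\M(J)$.
A C*-algebra is \emph{subhomogeneous} if the dimensions of its irreducible representations have a finite bound; equivalently, if it embeds in a product of matrix algebras of bounded size.
We include the zero algebra.
This class is closed under subalgebras and quotients, and consists of nuclear C*-algebras.

The main construction is self-contained.
For its consequences we use the following results.
\begin{enumerate}[(A)]
\item A completely positive contraction from a separable nuclear C*-algebra to a quotient $B/J$ lifts to a completely positive contraction into $B$ \cite{CE76}.
\item If a quotient map onto a separable real Banach space has a Lipschitz right inverse, then it has a bounded linear right inverse \cite{GK03}.
\item The reduced C*-algebra of a countable linear group is exact \cite{GHW05}. If $B$ is unital and exact then (\ref{eq:ext}) is locally split, by results of Effros, Haagerup and Kirchberg; see \cite[Chapter 9]{BO08}.
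\item If a C*-algebra acts irreducibly on $H$, then every linear isometry from a finite dimensional subspace of $H$ into $H$ is the restriction of an element of the algebra of norm at most $2$. This is Kadison's transitivity theorem; see \cite[Section 2.7]{Ped79}.
\end{enumerate}

\subsection{Ternary rings of operators}

A \emph{TRO} is a closed space of operators $M$ with $MM^*M \subseteq M$.
If $D$ is a C*-algebra then the space $\C_k(D)$ of columns of length $k$ over $D$ is a TRO.
When $D$ is finite dimensional, every $m \in \C_k(D)$ has a polar decomposition $m = v|m|$, with $|m| = (m^*m)^{1/2} \in D$ and $v$ a contraction in $\C_k(D)$.

Let $E$ be a C*-algebra and let $D_1, D_2$ be C*-subalgebras that contain its unit.
Then
\[
M_k(E) = \ncl{\C_k(D_2) \, E \, \C_k(D_1)^*} \qand E = \ncl{\C_k(D_2)^* \, M_k(E) \, \C_k(D_1)},
\]
which is the instance of (\ref{eq:tro}) that we will need.

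\subsection{Group algebras}

Groups are discrete, $[x,y] = xyx^{-1}y^{-1}$, and $\bC G$ is the group algebra of $G$.
A function $\varphi$ on $G$ extends to $\bC G$ by $\varphi(\nu) = \sum_g \nu(g) \varphi(g)$, and so do representations.
A \emph{probability measure} is a convex combination of group elements.
For a finite subgroup $X$ we write
\[
m_X = \frac{1}{|X|} \sum_{x \in X} x .
\]
If $F$ is finite then $\ca(F)$ is $\bC F$ with the norm $\max_\alpha \nor{\alpha(\nu)}$, where $\alpha$ runs over the irreducible unitary representations of $F$.

\section{Trace Coefficients}\label{S: tc}

\subsection{Bimodule maps}

We begin with the functions that a bounded section will provide.

\begin{definition}\label{D: tc}
A function $\varphi \colon G \to \bC$ is a \emph{trace coefficient with bound $c$} if
\[
\varphi(g) = \tau\big(\pi(g)^* \, T(\pi(g))\big) \quad \text{for all } g \in G,
\]
where $B$ is a unital C*-algebra, $\tau$ is a tracial state on $B$, $\pi$ is a homomorphism from $G$ to the unitary group of $B$, and $T \colon B \to B$ is linear with $\nor{T} \leq c$.
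For $\nu \in \bC G$ we set
\[
\tc{\nu} = \sup\{ |\varphi(\nu)| : \varphi \text{ is a trace coefficient with bound } 1\}.
\]
\end{definition}

We stress that no assumption is made on the matrix amplifications of $T$.
It is clear that $\tc{\cdot}$ is a seminorm dominated by the $\ell^1$-norm.

\begin{lemma}\label{L: translate}
If $\mu$ and $\mu'$ are probability measures then $\tc{\mu \nu \mu'} \leq \tc{\nu}$ for all $\nu \in \bC G$.
\end{lemma}

\begin{proof}
Let $\varphi$ be given by $(B, \tau, \pi, T)$ and set
\begin{equation}\label{eq:average}
T'(b) = \sum_{x, y \in G} \mu(x) \mu'(y) \, \pi(x)^* \, T\big(\pi(x) b \pi(y)\big) \, \pi(y)^*.
\end{equation}
Then $\nor{T'} \leq \nor{T}$.
Since $\tau$ is a trace, the trace coefficient given by $(B, \tau, \pi, T')$ is $g \mapsto \varphi(\mu g \mu')$.
\end{proof}

The next statement is a special case of \cite[Theorem 2.1]{Smi91}.
We include the proof in the form of a passage through a strong TRO equivalence.

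\begin{proposition}\label{P: cb}
Let $E$ be a finite dimensional C*-algebra, let $D_1, D_2$ be C*-subalgebras that contain its unit, and let $\alpha \colon E \to \B(H)$ be a unital $*$-representation with $\dim H < \infty$.
Suppose that each of $\alpha(D_1)$ and $\alpha(D_2)$ has a cyclic vector.
If a linear map $S \colon E \to \B(H)$ satisfies
\[
S(d_2 a d_1) = \alpha(d_2) S(a) \alpha(d_1) \quad \text{for all } a \in E, \, d_1 \in D_1, \, d_2 \in D_2,
\]
then $\nor{S}_{\mathrm{cb}} = \nor{S}$.
\end{proposition}

\begin{proof}
We apply $\alpha$ entrywise to columns.
Fix $a \in M_k(E)$ and $\xi, \eta \in H^k$.
If $\xi_0$ is cyclic for $\alpha(D_1)$ then $\xi = \alpha(m) \xi_0$ for some $m \in \C_k(D_1)$.
Write $m = v|m|$ and put $\xi_1 = \alpha(|m|)\xi_0$.
Then $\xi = \alpha(v) \xi_1$ and $\nor{\xi_1} = \nor{\xi}$.
In the same way $\eta = \alpha(w) \eta_1$ for a contraction $w \in \C_k(D_2)$ and a vector with $\nor{\eta_1} = \nor{\eta}$.
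The bimodule property gives $\alpha(w)^* S_k(a) \alpha(v) = S(w^* a v)$, where $S_k$ is the $k$-th amplification of $S$.
Hence
\[
|\sca{S_k(a) \xi, \eta}| = |\sca{S(w^* a v) \xi_1, \eta_1}| \leq \nor{S} \nor{a} \nor{\xi} \nor{\eta}. \qedhere
\]
\end{proof}

\begin{proposition}\label{P: finite}
Let $F$ be a finite subgroup of $G$ and let $X, Y$ be subgroups of $F$.
Suppose that every irreducible representation of $F$ has a cyclic vector for $X$ and a cyclic vector for $Y$.
If $\nu \in \bC F$ satisfies $\nu = m_X \nu m_Y$, then
\[
\tc{\nu} \leq \nor{\nu}_{\ca(F)}.
\]
\end{proposition}

\begin{proof}
Let $\varphi$ be given by $(B, \tau, \pi, T)$ with $\nor{T} \leq 1$.
We replace $T$ by the map (\ref{eq:average}) for $\mu = m_X$ and $\mu' = m_Y$.
This does not change $\varphi(\nu)$, and we obtain
\[
T(\pi(x) b \pi(y)) = \pi(x) T(b) \pi(y) \quad \text{for all } x \in X, \, y \in Y, \, b \in B.
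\]

For the first step we decompose $\tau$.
Let $\alpha \colon F \to M_N$ be an irreducible representation, let $p_\alpha$ be its central projection in $\ca(F)$, and set $s_\alpha = \tau(\pi(p_\alpha))$.
The numbers $s_\alpha$ are non-negative and add up to $1$.
Let $(u_{ij})$ be the matrix units of $p_\alpha \ca(F)$ that $\alpha$ sends to the standard ones, so that $\tau(\pi(u_{11})) = s_\alpha / N$.
When $s_\alpha > 0$ define
\[
E_\alpha \colon B \to M_N, \qquad E_\alpha(b) = \frac{N}{s_\alpha} \big[ \tau\big(\pi(u_{1i}) \, b \, \pi(u_{j1})\big) \big]_{i,j}.
\]
This map is unital and completely positive, hence contractive.
Checking on matrix units shows that
\[
E_\alpha(\pi(a) b \pi(a')) = \alpha(a) E_\alpha(b) \alpha(a')
\qand
s_\alpha \tr(E_\alpha(b)) = \tau(\pi(p_\alpha) b)
\]
for $a, a' \in \ca(F)$ and $b \in B$.
If $s_\alpha = 0$ then $\tau(\pi(p_\alpha) b) = 0$ by the Cauchy--Schwarz inequality.
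Thus for the contractions $S_\alpha = E_\alpha \circ T \circ \pi \colon \ca(F) \to M_N$ we have
\begin{equation}\label{eq:decompose}
\varphi(g) = \sum_{s_\alpha > 0} s_\alpha \tr\big(\alpha(g)^* S_\alpha(g)\big) \quad \text{for all } g \in F.
\end{equation}

For the second step, notice that $S_\alpha$ is a left $\ca(X)$-module map and a right $\ca(Y)$-module map.
By Proposition \ref{P: cb} it is completely contractive.
Let $\overline{\alpha}$ be the entrywise complex conjugate of $\alpha$ and let $\Omega = N^{-1/2} \sum_i e_i \otimes e_i$.
Then
\[
\sum_{g \in F} \nu(g) \tr\big(\alpha(g)^* S_\alpha(g)\big)
=
\Big\langle (S_\alpha \otimes \id) \Big( \sum_{g \in F} \nu(g) \, g \otimes \overline{\alpha}(g) \Big) \Omega, \Omega \Big\rangle.
\]
Since $g \mapsto g \otimes \overline{\alpha}(g)$ is a unitary representation of $F$, the modulus of the right hand side is at most $\nor{\nu}_{\ca(F)}$.
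Together with (\ref{eq:decompose}) this gives $|\varphi(\nu)| \leq \nor{\nu}_{\ca(F)}$.
\end{proof}

\subsection{Heisenberg triples}

We now pass to the groups for which the cyclicity hypothesis is automatic.

\begin{definition}
A \emph{Heisenberg triple} $(X, Y, Z)$ in $G$ consists of finite abelian subgroups such that the elements of $Z$ commute with those of $X$ and $Y$, and $[x,y] \in Z$ for all $x \in X$, $y \in Y$.
For a character $\psi$ of $Z$ we set
\[
X_\psi = \{x \in X : \psi([x,y]) = 1 \text{ for all } y \in Y\} \qand \kappa(\psi) = |X| / |X_\psi|.
\]
\end{definition}

The map $(x,y) \mapsto \psi([x,y])$ is a bicharacter.
Hence $\kappa(\psi)$ is unchanged when $X$ and $Y$ are interchanged.
If $X$ and $Y$ are vector spaces over $\bF_2$ then $\kappa(\psi) = 2^r$, where $r$ is the rank of the associated bilinear form.

\begin{theorem}\label{T: key}
Let $(X,Y,Z)$ be a Heisenberg triple in $G$.
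Then for every $\zeta \in \bC Z$ we have
\[
\tc{m_X \, \zeta \, m_Y} \leq \max_{\psi \in \widehat{Z}} \, |\psi(\zeta)| \, \kappa(\psi)^{-1/2}.
\]
\end{theorem}

\begin{proof}
The set $F = XYZ = YXZ$ is a finite group in which $Z$ is central.
Let $\alpha$ be an irreducible representation of $F$ on $H$.
Then $Z$ acts by a character $\psi$.
As $Y$ is abelian, $\alpha(Y)$ has a common eigenvector $\xi \neq 0$, and so
\[
H = \operatorname{span} \alpha(XYZ) \xi = \operatorname{span} \alpha(X) \xi.
\]
Thus $X$ has a cyclic vector, and by symmetry so does $Y$.
In view of Proposition \ref{P: finite} it remains to estimate $\alpha(m_X \zeta m_Y) = \psi(\zeta) \alpha(m_X m_Y)$.

For $x \in X$ and $y \in Y$ we have
\[
\alpha(m_Y x m_Y) = \alpha(m_Y \, y x y^{-1} m_Y) = \psi([y,x]) \, \alpha(m_Y x m_Y).
\]
Therefore $\alpha(m_Y x m_Y) = 0$ unless $x \in X_\psi$.
It follows that
\[
\nor{\alpha(m_X m_Y)}^2 = \nor{\alpha(m_Y m_X m_Y)} \leq |X_\psi| / |X|,
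\]
as required.
\end{proof}

\section{Uncomplemented Ideals}\label{S: unc}

Let $R = \bF_2[t]$ and let $R_d$ be the additive group of the polynomials of degree less than $d$.
We work in the countable group
\[
\Gamma = \left\{ \begin{bmatrix} 1 & u & f \\ 0 & g & v \\ 0 & 0 & 1 \end{bmatrix} : g \in \SL_3(R), \, u \in M_{1,3}(R), \, v \in M_{3,1}(R), \, f \in R \right\} \subseteq \SL_5(R).
\]
Rows and columns are indexed by $0, \dots, 4$, and $\SL_3(R)$ is identified with the middle block.
We write $E_{ij}$ for the matrix units, $e_{ij}(f) = I + f E_{ij}$ for the elementary matrices, and $m_{ij}(d)$ for the uniform probability measure on the group $e_{ij}(R_d)$.
For distinct $i,j,k$, the element $e_{ik}(f'')$ commutes with $e_{ij}(f)$ and $e_{jk}(f')$, and
\[
[e_{ij}(f), e_{jk}(f')] = e_{ik}(ff').
\]
The subgroup $\Lambda = e_{04}(R)$ is central in $\Gamma$.
Let $\ell_n(f)$ be the coefficient of $t^n$ in $f$, and define characters of $\Lambda$ by
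\[
\chi_n(e_{04}(f)) = (-1)^{\ell_n(f)}, \qquad n \geq 1.
\]
For each $z \in \Lambda$ we have $\chi_n(z) = 1$ for all sufficiently large $n$.

\subsection{A Cauchy sequence of measures}

The first lemma allows us to change the size of a root subgroup that sits between its two neighbours.

\begin{lemma}\label{L: move}
Let $\{i,j,k\} = \{1,2,3\}$ and let $a,b,c$ be positive integers with
\[
r := \min\{a, \, b, \, c+1, \, a+b-1-c\} \geq 1.
\]
Then for $\zeta = m_{ik}(c) - m_{ik}(c+1)$ we have
\[
\tc{m_{ij}(a) \, \zeta \, m_{jk}(b)} \leq 2^{-r/2} \qand \tc{m_{jk}(b) \, \zeta \, m_{ij}(a)} \leq 2^{-r/2}.
\]
\end{lemma}

\begin{proof}
The groups $e_{ij}(R_a)$, $e_{jk}(R_b)$ and $Z = e_{ik}(R_{a+b})$ form a Heisenberg triple, and $\zeta \in \bC Z$.
A character of $Z$ has the form $\psi(e_{ik}(f)) = (-1)^{\ell(f)}$ for a linear functional $\ell \colon R_{a+b} \to \bF_2$.
We have $\psi(\zeta) = 1$ if $\ell(R_c) = 0$ and $\ell(t^c) = 1$, and $\psi(\zeta) = 0$ otherwise.

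In the first case consider the bilinear form $(f,f') \mapsto \ell(ff')$ on $R_a \times R_b$.
The set $I$ of integers $p$ with $0 \leq p < a$ and $0 \leq c - p < b$ has $r$ elements.
For $p, p' \in I$ the value $\ell(t^p \cdot t^{c - p'})$ is $0$ when $p < p'$ and is $1$ when $p = p'$.
So the form has an invertible triangular submatrix of size $r$, and $\kappa(\psi) \geq 2^r$.
Theorem \ref{T: key} now gives both inequalities.
\end{proof}

Let $U_d$ be the group of upper unitriangular matrices in $\SL_3(R)$ whose $(1,2)$ and $(2,3)$ entries lie in $R_d$ and whose $(1,3)$ entry lies in $R_{2d}$.
Let $L_d$ be its transpose, and set
\[
\mu_d = m_{U_d} \, m_{L_d}.
\]

\begin{proposition}\label{P: chain}
For $d \geq 3$ we have $\tc{\mu_{d+1} - \mu_d} \leq 8(d+1) \, 2^{-d/2}$.
\end{proposition}

\begin{proof}
For a tuple $\mathbf{c} = (c_1, \dots, c_6)$ of positive integers consider the two words
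\begin{align*}
W(\mathbf{c}) & = m_{12}(c_1) \, m_{13}(c_2) \, m_{23}(c_3) \; m_{21}(c_4) \, m_{31}(c_5) \, m_{32}(c_6), \\
W'(\mathbf{c}) & = m_{23}(c_3) \, m_{13}(c_2) \, m_{12}(c_1) \; m_{32}(c_6) \, m_{31}(c_5) \, m_{21}(c_4).
\end{align*}
If $c_2 \geq c_1 + c_3$, then the first three letters of either word multiply to the uniform measure on the same finite group of upper unitriangular matrices.
The same holds for the last three letters and lower unitriangular matrices if $c_5 \geq c_4 + c_6$.
Hence
\begin{equation}\label{eq:swap}
W(\mathbf{c}) = W'(\mathbf{c}) \quad \text{whenever } c_2 \geq c_1 + c_3 \text{ and } c_5 \geq c_4 + c_6.
\end{equation}
In particular $\mu_d = W(\mathbf{c}) = W'(\mathbf{c})$ for $\mathbf{c} = (d, 2d, d, d, 2d, d)$.

In both words each of the four interior letters is of type $m_{ik}$ with neighbours of types $m_{ij}$ and $m_{jk}$, in some order.
A \emph{move} changes the parameter of an interior letter from $c$ to $c+1$, or from $c+1$ to $c$.
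By Lemmas \ref{L: translate} and \ref{L: move}, a move changes the word by at most $2^{-r/2}$ in $\tc{\cdot}$, where $r$ is computed from $c$ and the parameters $a,b$ of the neighbours.
Starting from $\mu_d$, we make the following moves from top to bottom.
\[
\begin{array}{c|c|l|c|c|c}
\text{word} & \text{parameter} & \text{change} & \text{neighbours} & \text{moves} & r \geq \\ \hline
W & c_3 & d \to 2d & 2d, \ d & d & d \\
W & c_2 & 2d \to 2d+2 & d, \ 2d & 2 & d-2 \\
W & c_3 & 2d \to d+1 & 2d+2, \ d & d-1 & d \\
W & c_4 & d \to 2d & d+1, \ 2d & d & d \\
W & c_5 & 2d \to 2d+2 & 2d, \ d & 2 & d-2 \\
W & c_4 & 2d \to d+1 & d+1, \ 2d+2 & d-1 & d \\ \hline
W' & c_1 & d \to d+1 & 2d+2, \ d & 1 & d \\
W' & c_6 & d \to d+1 & d+1, \ 2d+2 & 1 & d
\end{array}
\]
After the first six rows the tuple is $(d, 2d+2, d+1, d+1, 2d+2, d)$, so (\ref{eq:swap}) allows us to pass from $W$ to $W'$.
After the last row we have reached $\mu_{d+1}$.
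There are $4d+4$ moves, and each one costs at most $2^{-(d-2)/2}$.
\end{proof}

\subsection{Central characters}

For $r \geq 3$ we define a probability measure on $\Gamma$ and a constant by
\[
\nu_r = m_{01}(r) \, \mu_r \, m_{34}(r)
\qand
\varepsilon_r = 2^{(1-r)/2} + \sum_{d \geq r} 8(d+1) \, 2^{-d/2}.
\]
Notice that $\varepsilon_r \to 0$.
The essential feature of the next estimate is that the measure $\nu_r$ does not depend on $n$.

\begin{proposition}\label{P: central}
Let $r \geq 3$ and $n \geq 2r$.
Let $\varphi$ be a trace coefficient of $\Gamma$ with bound $c$ such that
\[
\varphi(z g) = \chi_n(z) \varphi(g) \quad \text{for all } z \in \Lambda, \, g \in \Gamma.
\]
Then $|\varphi(\nu_r)| \leq c \, \varepsilon_r$.
\end{proposition}

\begin{proof}
Put $X = e_{01}(R_r)$ and $Y = e_{34}(R_r)$.
By Lemma \ref{L: translate} and Proposition \ref{P: chain} we have
\[
|\varphi(\nu_r) - \varphi(m_X \mu_n m_Y)| \leq c \sum_{d \geq r} 8(d+1) \, 2^{-d/2}.
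\]
Thus it suffices to show that $|\varphi(m_X \mu_n m_Y)| \leq c \, 2^{(1-r)/2}$.

First fix $g \in \SL_3(R)$ and let $Y^g = g Y g^{-1}$, so that $m_X g m_Y = m_X m_{Y^g} g$.
Since $g e_{34}(f') g^{-1} = I + f' \sum_{i=1}^3 g_{i3} E_{i4}$, we get
\[
[e_{01}(f), \, g e_{34}(f') g^{-1}] = e_{04}(f g_{13} f').
\]
Hence $(X, Y^g, Z)$ is a Heisenberg triple for $Z = e_{04}(R_s)$ and $s$ large.
Let $\zeta = |Z|^{-1} \sum_{z \in Z} \chi_n(z) z$.
The hypothesis on $\varphi$ gives $\varphi(m_X g m_Y) = \varphi(m_X \zeta m_{Y^g} g)$.
Moreover $\psi(\zeta) = 1$ for $\psi = \chi_n|_Z$, and $\psi(\zeta) = 0$ for all other characters of $Z$.
Lemma \ref{L: translate} and Theorem \ref{T: key} then yield
\begin{equation}\label{eq:kernel}
|\varphi(m_X g m_Y)| \leq c \, \big( 2^{-r} \, |N(g_{13})| \big)^{1/2},
\end{equation}
where
\[
N(w) = \{f \in R_r : \ell_n(f w f') = 0 \text{ for all } f' \in R_r\}.
\]

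Now let $g$ be distributed according to $\mu_n$.
For $u \in U_n$ and $l \in L_n$ we have $(ul)_{13} = u_{13}$, so $w = g_{13}$ is uniformly distributed on $R_{2n}$.
Fix $0 \neq f \in R_r$.
For $0 \neq f' \in R_r$ the polynomial $ff'$ has some degree $p \leq 2r - 2 \leq n$, and then $\ell_n(f t^{n-p} f') = 1$ with $t^{n-p} \in R_{2n}$.
This shows that the linear map
\[
R_{2n} \to \operatorname{Hom}(R_r, \bF_2), \qquad w \mapsto \big(f' \mapsto \ell_n(f w f')\big)
\]
is onto.
Therefore $f \in N(w)$ with probability $2^{-r}$, and the expectation of $|N(w)|$ is $1 + (2^r - 1) 2^{-r} < 2$.
Averaging (\ref{eq:kernel}) over $g$ and using the concavity of the square root completes the proof.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{T: criterion}
Let $J$ be an ideal in a unital C*-algebra $B$, let $\pi$ be a homomorphism from $\Gamma$ to the unitary group of $B$, and let $(\tau_n)$ be a sequence of tracial states on $B$.
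Suppose that
\begin{enumerate}[\upshape (i)]
\item $\tau_n(\pi(z)) = \chi_n(z)$ for all $z \in \Lambda$ and $n \geq 1$;
\item $\lim_n \tau_n(b) = 0$ for all $b \in J$;
\item $\pi(z) - 1 \in J$ for all $z \in \Lambda$.
\end{enumerate}
Then $J$ is not complemented in $B$.
If in addition $B/J$ is separable, then the quotient map $q \colon B \to B/J$ has no Lipschitz section.
\end{theorem}

\begin{proof}
Suppose that $\sigma$ is a bounded linear section, and let $T = \sigma \circ q$.
Consider the trace coefficients
\[
\varphi_n(g) = \tau_n\big(\pi(g)^* \, T(\pi(g))\big),
\]
all of which have bound $\nor{T}$.
Since $T(\pi(g)) - \pi(g) \in J$, item (ii) gives $\varphi_n(g) \to 1$ for every $g \in \Gamma$.

Let $z \in \Lambda$.
Item (iii) gives $T(\pi(zg)) = T(\pi(g))$.
The unitary $\pi(z)$ is selfadjoint, so by (i) we have $\tau_n((\pi(z) - \chi_n(z))^2) = 0$.
Hence $\tau_n(\pi(z) b) = \chi_n(z) \tau_n(b)$ for all $b \in B$.
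As $z$ is central in $\Gamma$, we conclude that $\varphi_n(zg) = \chi_n(z) \varphi_n(g)$.
Proposition \ref{P: central} applies for each fixed $r \geq 3$ and gives
\[
1 = \lim_n |\varphi_n(\nu_r)| \leq \nor{T} \varepsilon_r.
\]
This is impossible for large $r$.

For the last assertion, a Lipschitz section would give a bounded real linear section $\sigma$ by (B).
Then $a \mapsto \frac12(\sigma(a) - i \sigma(ia))$ would be a bounded complex linear section.
\end{proof}

\begin{theorem}\label{T: matrices}
There are positive integers $N_n$ and a separable unital C*-algebra $B_0$ with
\[
\bigoplus_n M_{N_n} \subseteq B_0 \subseteq \prod_n M_{N_n},
\]
such that the ideal $\bigoplus_n M_{N_n}$ is not complemented in $B_0$.
\end{theorem}

\begin{proof}
Let $\Gamma_n$ be the image of $\Gamma$ in the finite group $\SL_5(R / t^{n+1} R)$.
The character $\chi_n$ descends to the image of $\Lambda$, which is central in $\Gamma_n$.
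By inducing it to $\Gamma_n$ we obtain a finite dimensional unitary representation $\pi_n \colon \Gamma \to M_{N_n}$ with $\pi_n(z) = \chi_n(z) I$ for $z \in \Lambda$.

Set $\pi = (\pi_n)_n$ and $J = \bigoplus_n M_{N_n}$, and let $B_0$ be the C*-algebra generated by $J$ and $\pi(\Gamma)$.
Let $\tau_n$ be the normalized trace of the $n$-th coordinate.
Items (i) and (ii) of Theorem \ref{T: criterion} are immediate.
Item (iii) holds since $\pi(z) - 1$ has finitely many non-zero coordinates.
\end{proof}

\begin{corollary}\label{C: K}
There is a separable C*-algebra $B$ with $\K \subseteq B \subseteq \B(\ell^2)$ such that $\K$ is not complemented in $B$.
Moreover $B \to B/\K$ has no Lipschitz section.
\end{corollary}

\begin{proof}
Let $B_0$ act on the Hilbert space direct sum of the $\bC^{N_n}$, which we identify with $\ell^2$, and set $B = B_0 + \K$.
The compression $\Delta$ to the diagonal blocks maps $\K$ onto $\bigoplus_n M_{N_n}$.
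If $P$ were a projection from $B$ onto $\K$, then $\Delta \circ P|_{B_0}$ would be a projection onto $\bigoplus_n M_{N_n}$.
The second assertion follows from (B) as before.
\end{proof}

\section{Applications}\label{S: app}

\subsection{The mixed separable extension property}

Following \cite{OR01}, an operator space $E$ has the \emph{mixed separable extension property} if, for all separable operator spaces $V_0 \subseteq V$, every completely bounded map $V_0 \to E$ has a bounded linear extension $V \to E$.
By Sobczyk's theorem $c_0$ has this property.
We write $\K_\infty(E) = E \otimes_{\min} \K$ for the stabilization of $E$, which is strongly TRO equivalent to $E$; see the proof of \cite[Theorem 4.3]{EK17}.

\begin{corollary}\label{C: MSEP}
If $E$ is a non-zero operator space, then $\K_\infty(E)$ fails the mixed separable extension property.
In particular $\K$ fails it.
\end{corollary}

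\begin{proof}
Choose $x \in E$ and $f \in E^*$ with $f(x) = 1$, and let $B$ be as in Corollary \ref{C: K}.
The map $k \mapsto x \otimes k$ is completely bounded on $\K$.
If it had a bounded extension $S \colon B \to \K_\infty(E)$, then $(f \otimes \id) \circ S$ would be a projection from $B$ onto $\K$.
\end{proof}

\subsection{Group C*-algebras}

The subgroup $\Lambda$ is amenable, so the quotient map $\Gamma \to \Gamma / \Lambda$ extends to the reduced C*-algebras as well as to the full ones.

\begin{theorem}\label{T: group}
The quotient maps
\[
\ca_r(\Gamma) \to \ca_r(\Gamma/\Lambda) \qand \ca(\Gamma) \to \ca(\Gamma/\Lambda)
\]
have no bounded linear sections, and no Lipschitz sections.
The C*-algebra $\ca_r(\Gamma)$ is exact, and the first of these extensions is locally split.
\end{theorem}

\begin{proof}
Let $B$ be either $\ca_r(\Gamma)$ or $\ca(\Gamma)$, let $\pi$ be the canonical representation, and let $J$ be the kernel of the quotient map.
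Composing the canonical conditional expectation from $B$ onto $\ca(\Lambda)$ with $\chi_n$ gives a state $\tau_n$ such that
\[
\tau_n(\pi(g)) = \begin{cases} \chi_n(g) & \text{if } g \in \Lambda, \\ 0 & \text{otherwise.} \end{cases}
\]
It is tracial because $\Lambda$ is central.
Since $\chi_n \to 1$ pointwise, the states $\tau_n$ converge in the w*-topology to the composition of the quotient map with the canonical trace of $\Gamma/\Lambda$.
This limit vanishes on $J$.
Thus item (ii) of Theorem \ref{T: criterion} holds, and items (i) and (iii) are clear.
The last assertion is (C), since $\Gamma$ is linear over the field $\bF_2(t)$.
\end{proof}

\begin{remark}
The features of Corollary \ref{C: K} and of Theorem \ref{T: group} cannot occur in the same example.
By the lifting theorem of Effros and Haagerup \cite{EH85}, a locally split extension with nuclear ideal and separable quotient has a completely positive section.
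\end{remark}

\subsection{Corona algebras}

We end by describing the ideals for which the lifting problem has a positive answer.
For these the section can always be chosen completely positive.

\begin{theorem}\label{T: corona}
For a $\sigma$-unital C*-algebra $J$ the following are equivalent:
\begin{enumerate}[\upshape (i)]
\item every extension \textup{(\ref{eq:ext})} with $B/J$ separable has a completely positive contractive section;
\item every extension \textup{(\ref{eq:ext})} with $B/J$ separable has a bounded linear section;
\item $\M(J)/J$ is subhomogeneous.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C: simple}
Let $J$ be a non-zero separable C*-algebra that is either stable, or simple and non-unital.
Then $J$ is an uncomplemented ideal in some separable C*-algebra.
\end{corollary}

The proofs follow from two lemmas.
Fix a strictly positive contraction $h \in J$.
Irreducible representations of $J$ are extended to $\M(J)$ without change of notation.
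We consider the following condition.
\begin{enumerate}
\item[$(*)$] For all $\varepsilon > 0$ and $N \geq 1$ there is an irreducible representation $\rho$ of $J$ such that the spectral projection $1_{(0,\varepsilon)}(\rho(h))$ has rank at least $N$.
\end{enumerate}

\begin{lemma}\label{L: rank}
If $\M(J)/J$ is not subhomogeneous then $(*)$ holds.
\end{lemma}

\begin{proof}
Suppose that $(*)$ fails for $\varepsilon$ and $N$, and let $a = (1 - h/\varepsilon)_+ \in \M(J)$.
If $\rho$ is an irreducible representation of $J$ then $\rho(h)$ is injective, and so $\rho(a)$ has rank less than $N$.
These representations separate the points of $\M(J)$.
Hence the C*-algebra $\ncl{a \M(J) a}$ is subhomogeneous.
Since $1 - a \in J$, it maps onto $\M(J)/J$, which is then subhomogeneous too.
\end{proof}

The second lemma factors the identity map through rows over $J$, in the spirit of the proof of \cite[Theorem 4.6]{EK17}.

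\begin{lemma}\label{L: transplant}
Suppose that $(*)$ holds and let $(N_n)$ be a sequence of positive integers.
Then there are bounded linear maps
\[
\Phi \colon \prod_n M_{N_n} \to \M(J) \qand \Psi \colon \M(J) \to \prod_n M_{N_n}
\]
such that $\Psi \circ \Phi = \id$, $\Phi(\bigoplus_n M_{N_n}) \subseteq J$ and $\Psi(J) \subseteq \bigoplus_n M_{N_n}$.
\end{lemma}

\begin{proof}
Using $(*)$ we choose inductively numbers $0 < \alpha_n < \beta_n \leq 2^{-n}$ with $\beta_{n+1} < \alpha_n$, and irreducible representations $\rho_n$ of $J$, such that the range $H_n$ of $1_{(\alpha_n, \beta_n)}(\rho_n(h))$ has dimension at least $N_n$.
Let $f_n \geq 0$ be a continuous function that is non-zero exactly on $(\alpha_n, \beta_n)$, and set
\[
J_n = \ncl{f_n(h) J f_n(h)}.
\]
These hereditary subalgebras are mutually orthogonal.
The algebra $\rho_n(J_n)$ acts irreducibly on $H_n$, while $\rho_n(J_m)$ annihilates $H_n$ for $m \neq n$.
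Moreover $\nor{ha}$ and $\nor{ah}$ are at most $2^{-n} \nor{a}$ for $a \in J_n$.

Fix $n$ and write $N = N_n$.
Choose an isometry $V_n \colon \bC^N \to H_n$ and a unit vector $\xi \in H_n$.
The algebra $M_N(J_n)$ acts irreducibly on $H_n \otimes \bC^N$.
By (D) it contains an element of norm at most $2$ that sends $V_n e_j \otimes e_1$ to $\xi \otimes e_j$ for all $j$.
The adjoint of its first column is a row $v = [v_1, \dots, v_N]$ over $J_n$ with $\nor{v} \leq 2$ and
\[
\rho_n(v_i)^* V_n e_j = \delta_{ij} \, \xi \quad \text{for all } i, j.
\]
Define $\Phi_n \colon M_N \to J_n$ by $\Phi_n(x) = \sum_{i,j} x_{ij} v_i v_j^*$.
Then $\nor{\Phi_n} \leq 4$ and $V_n^* \rho_n(\Phi_n(x)) V_n = x$.

We now set
\[
\Phi((x_n)_n) = \sum_n \Phi_n(x_n) \qand \Psi(b) = (V_n^* \rho_n(b) V_n)_n.
\]
By orthogonality, the partial sums of the series have norm at most $4 \sup_n \nor{x_n}$, and the series converges in norm when $\nor{x_n} \to 0$.
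In general it converges in norm after multiplication by $h$ on either side.
Since $hJ$ and $Jh$ are dense in $J$, it converges strictly in $\M(J)$.
Each $\rho_n$ carries bounded strictly convergent sequences to strongly convergent ones, and so $\Psi \circ \Phi = \id$.
Finally $\nor{\rho_n(ah) V_n} \leq 2^{-n} \nor{a}$ for $a \in J$.
Hence $\Psi$ maps $Jh$, and therefore $J$, into $\bigoplus_n M_{N_n}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T: corona}}]
It is trivial that (i) implies (ii).

Suppose that $(*)$ holds.
Let $(N_n)$ and $B_0$ be as in Theorem \ref{T: matrices}, and let $\Phi$ and $\Psi$ be given by Lemma \ref{L: transplant}.
Let $B$ be the C*-subalgebra of $\M(J)$ generated by $J$ and $\Phi(B_0)$.
Then $B/J$ is separable.
If $P$ were a projection from $B$ onto $J$, then $\Psi \circ P \circ \Phi|_{B_0}$ would be a projection onto $\bigoplus_n M_{N_n}$, which is a contradiction.
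Thus $(*)$ rules out (ii), and by Lemma \ref{L: rank} we get that (ii) implies (iii).

Suppose that (iii) holds.
Let an extension (\ref{eq:ext}) with separable quotient be given, and let $\theta \colon B/J \to \M(J)/J$ be its Busby invariant.
Recall that $B$ is canonically isomorphic to
\[
\{(b, a) \in \M(J) \oplus B/J : b + J = \theta(a)\}.
\]
The range of $\theta$ is separable and subhomogeneous, hence nuclear.
By (A) it has a completely positive contractive lifting $s$ into $\M(J)$.
Then $a \mapsto (s(\theta(a)), a)$ is the section required in (i).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C: simple}}]
If $J$ is stable then the non-zero algebra $\M(J)/J$ contains a unital copy of $M_k$ for every $k$, so it is not subhomogeneous.
If $J$ is simple and non-unital, then the spectrum of $h$ accumulates at $0$ and every irreducible representation of $J$ is faithful.
In both cases $(*)$ holds.
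The C*-algebra $B$ in the proof of Theorem \ref{T: corona} is separable when $J$ is, and $J$ is not complemented in it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And74} T.B. Andersen, \emph{Linear extensions, projections, and split faces}, J. Funct. Anal. \textbf{17} (1974), 161--173.

\bibitem{And78} J. Anderson, \emph{A C*-algebra $A$ for which $\operatorname{Ext}(A)$ is not a group}, Ann. of Math. \textbf{107} (1978), 455--458.

\bibitem{Ando75} T. Ando, \emph{A theorem on nonempty intersection of convex sets and its application}, J. Approx. Theory \textbf{13} (1975), 158--166.

\bibitem{BO08} N.P. Brown and N. Ozawa, \emph{C*-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CE76} M.-D. Choi and E.G. Effros, \emph{The completely positive lifting problem for C*-algebras}, Ann. of Math. \textbf{104} (1976), 585--609.

\bibitem{CE77} M.-D. Choi and E.G. Effros, \emph{Lifting problems and the cohomology of C*-algebras}, Canad. J. Math. \textbf{29} (1977), 1092--1111.

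\bibitem{EH85} E.G. Effros and U. Haagerup, \emph{Lifting problems and local reflexivity for C*-algebras}, Duke Math. J. \textbf{52} (1985), 103--128.

\bibitem{EK17} G.K. Eleftherakis and E.T.A. Kakariadis, \emph{Strong Morita equivalence of operator spaces}, J. Math. Anal. Appl. \textbf{446} (2017), 1632--1653.

\bibitem{Enf73} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{GK03} G. Godefroy and N.J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003), 121--141.

\bibitem{GHW05} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005), 243--268.

\bibitem{HT05} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\operatorname{Ext}(\ca_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005), 711--775.

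\bibitem{ISW20} A. Ioana, P. Spaas and M. Wiersma, \emph{Cohomological obstructions to lifting properties for full C*-algebras of property (T) groups}, Geom. Funct. Anal. \textbf{30} (2020), 1402--1438.

\bibitem{JO01} W.B. Johnson and T. Oikhberg, \emph{Separable lifting property and extensions of local reflexivity}, Illinois J. Math. \textbf{45} (2001), 123--137.

\bibitem{dLdlS23} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, preprint, 2023.

\bibitem{Laf08} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem{LS11} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{NR03} M. Neal and B. Russo, \emph{Contractive projections and operator spaces}, Trans. Amer. Math. Soc. \textbf{355} (2003), 2223--2262.

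\bibitem{OR01} T. Oikhberg and H.P. Rosenthal, \emph{Extension properties for the space of compact operators}, J. Funct. Anal. \textbf{179} (2001), 251--308.

\bibitem{Opp23} I. Oppenheim, \emph{Banach property (T) for $\SL_n(\mathbb{Z})$ and its applications}, Invent. Math. \textbf{234} (2023), 893--930.

\bibitem{Oza01} N. Ozawa, \emph{On the lifting property for universal C*-algebras of operator spaces}, J. Operator Theory \textbf{46} (2001), 579--591.

\bibitem{Ped79} G.K. Pedersen, \emph{C*-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{Smi91} R.R. Smith, \emph{Completely bounded module maps and the Haagerup tensor product}, J. Funct. Anal. \textbf{102} (1991), 156--175.

\bibitem{Sob41} A. Sobczyk, \emph{Projection of the space $(m)$ on its subspace $(c_0)$}, Bull. Amer. Math. Soc. \textbf{47} (1941), 938--947.

\bibitem{Sza81} A. Szankowski, \emph{$B(H)$ does not have the approximation property}, Acta Math. \textbf{147} (1981), 89--108.

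\bibitem{Tho10} A. Thom, \emph{Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. \textbf{4} (2010), 195--208.

\bibitem{Was91} S. Wassermann, \emph{C*-algebras associated with groups with Kazhdan's property T}, Ann. of Math. \textbf{134} (1991), 423--431.

\end{thebibliography}

\end{document}
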